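# Vacuum data can imitate any matter: the reverse Burnett problem for the Einstein constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any manifold of dimension $n\ge3$, a smooth initial data set is a high-frequency limit of smooth vacuum data if and only if it satisfies the dominant energy condition. If the matter is compactly supported and the condition is strict at one point, the data need only be changed in a connected neighbourhood of the matter. No smallness, symmetry or genericity is assumed. As applications, we glue vacuum data across thin shells and fill in the region behind any trapped surface that bounds. We also construct smooth vacuum data on $\mathbb R^3$ containing an exact Kerr exterior and horizon, for every spin up to and including the extremal one.

## 1. Introduction

Let $M$ be a connected manifold without boundary, of dimension $n\ge3$. A *data set* $z=(g,k)$ consists of a smooth Riemannian metric and a smooth symmetric 2-tensor. Put
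$$\mu=\tfrac12\big(R_g+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$
The data are *vacuum* if $\mu=0$ and $J=0$. They satisfy the *dominant energy condition* (DEC) if $\mu\ge|J|_g$.

Fix a reference metric $\bar g$ with connection $\nabla$, and write $Y(z)=(\nabla g,k)$. We call $z$ the *Burnett limit* of $z_j$ if $g_j\to g$ locally uniformly and $Y(z_j)\to Y(z)$ weak-$*$ in $L^\infty_{\rm loc}$.

The reverse Burnett conjecture [Bu, HL] predicts that every Einstein–massless Vlasov spacetime is a high-frequency limit of vacuum spacetimes. We solve the corresponding problem for the constraint equations: *which data sets are Burnett limits of vacuum data?*

### Previous results

Touati [T1, T2] obtained small-data limits with finitely many null dusts. Huneau and Luk treated small data in $U(1)$ symmetry (see [HL]). Luk and Rodnianski [LR] treated large data with two null dusts. For $k=0$, Huneau and Luk conjectured that every metric with $R_g\ge0$ is a limit of scalar-flat metrics [HL, Conjecture 8.10]. Wan [W] recently proved this. His proof ends with a conformal change, so it is not localized.

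Localized deformation and gluing theorems for vacuum data [Co, CS, CD, MT] are perturbative. This includes the obstruction-free gluing of [CR, MOT], which uses oscillations near Minkowski data.

### New results

**Theorem A.** *A data set on $M$ is a Burnett limit of vacuum data sets on $M$ if and only if it satisfies the DEC.*

The main step is a localized statement. Write $g=\bar g(E\,\cdot,E\,\cdot)$ with $E$ positive and $\bar g$-symmetric. For a covector $\xi$ put $\hat\xi=\xi\circ E^{-1}$, so that $|\hat\xi|_{\bar g}=|\xi|_g$. Define
$$\Phi(z)=(\mu,\hat J).$$
A section $\sigma=(\sigma^0,\sigma^1)$ of $\mathbb R\oplus T^*M$ is *causal* if $\sigma^0\ge|\sigma^1|_{\bar g}$, and *timelike* if the inequality is strict. Thus the DEC says that $\Phi(z)$ is causal. Put $e_0=(1,0)$.

**Theorem B.** *Let $z$ be any data set, and let $\sigma$ be a smooth causal section that is timelike at some point. Let $U\supset\operatorname{supp}\sigma$ be open and connected. Assume that $\operatorname{supp}\sigma$ is compact or that $U=M$. Then $z$ is the Burnett limit of data sets $z_j$ with*
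$$\Phi(z_j)=\Phi(z)-\sigma,\qquad z_j=z\ \text{ outside }U,\qquad \sup_M|g_j-g|_g\to0 .$$
*If $k=0$ and $\sigma^1=0$, one can take $k_j=0$.*

With $\sigma=\Phi(z)$, a gluing performed with such matter becomes a gluing in vacuum. With $\sigma=\Phi(z)-\Lambda e_0$, the same holds with a cosmological constant.

For the applications, let $\Sigma$ be a closed connected hypersurface with Gaussian coordinates $g=ds^2+\gamma_s$. On the level sets of $s$, let $H=\operatorname{div}\partial_s$, $P=\operatorname{tr}_\gamma k$, and let $\alpha$ be the tangential part of $k(\partial_s,\cdot)$.

**Corollary C (thin shells).** *Let $z^\pm$ be vacuum data in Gaussian form near $\Sigma=\{s=0\}$, inducing the same metric on $\Sigma$. Suppose that on $\Sigma$*
$$H^--H^+>\sqrt{(P^+-P^-)^2+|\alpha^+-\alpha^-|^2}.\tag{1}$$
*For every small $\epsilon>0$ there are smooth vacuum data equal to $z^-$ for $s\le-\epsilon$ and to $z^+$ for $s\ge\epsilon$.*

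**Corollary D (trapped surfaces).** *Let $z$ be vacuum near $\Sigma$, with $|P|>|H|$ on $\Sigma$. Let $M_0$ be any compact connected manifold with boundary $\Sigma$. Then $z|_{s\le0}$ extends across $M_0$ as smooth vacuum data.*

**Corollary E (Kerr).** *Let $m>0$ and $|a|\le m$, and let $r_+$ be the event horizon radius. There are $r_1<r_+$ and smooth vacuum data on $\mathbb R^3$ which, outside a ball, coincide with the part $r\ge r_1$ of an ingoing Kerr–Schild slice of Kerr$(m,a)$.*

One-ended vacuum data producing an exact Kerr horizon were known for $|a|\ll m$ [LM, KU]. For $|a|=m$ they were recently obtained with regularity $H^{7/2-}\times H^{5/2-}$ [Cz]. Corollary E covers every spin, with smooth data. Those papers also produce a Cauchy surface lying before the black hole forms, which we do not.

**Corollary F (scalar curvature).** *If $f\le R_g$ is smooth and $R_g-f$ has compact support in a connected open set $U$, then $g$ is a uniform limit of metrics that equal $g$ outside $U$ and have scalar curvature exactly $f$. In particular, the hemisphere carries non-round metrics that are round near the boundary and have $R\equiv n(n-1)$.*

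Lohkamp [Lo] prescribed such a decrease up to an arbitrarily small error. The counterexamples to Min-Oo's conjecture in [BMN] have non-constant scalar curvature.

All our results concern initial data. We do not prove a uniform existence time for the evolutions of $z_j$, so we do not prove the spacetime conjecture.

### Method

The key tool is the idea of Mao and Tao [MT]. They invert the linearized constraints, with control of supports, by averaging fundamental solutions carried by curves. The idea has roots in work of Bogovskiĭ, Reshetnyak and Oh–Tataru, and its general variable-coefficient theory is in [IMOT].

Mao and Tao send their curves to infinity. We send ours into a small ball where $\sigma$ is timelike. High-frequency waves, in the tradition of Isaacson and Choquet-Bruhat, replace the matter. The solution operator moves all errors into the ball, where a change of the wave amplitudes absorbs them. No cokernel remains.

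The hat in $\Phi$ is a nonlinear form of the Corvino–Huang modification of the constraint map [CH].

## 2. Plane waves and necessity of the DEC

The coordinate formulas for $\mu$ and $J$ give
$$\Phi(z)=\nabla_i\big(A^i(g)Y\big)+Q(g)[Y]+c(x,g),\qquad Y=Y(z).\tag{2}$$
Here $A^i(g)$ is linear and $Q(g)$ is quadratic in $Y$. In a $\bar g$-orthonormal frame both are universal smooth functions of the matrix $g$. The term $c$ vanishes if $\bar g$ is flat.

In Gaussian coordinates, let $\mathrm{II}=\frac12\partial_s\gamma$ and let $\beta$ be the tangential part of $k$. Then
$$\begin{aligned}
\mu&=-\partial_sH+\tfrac12\big(R_\gamma-H^2-|\mathrm{II}|^2+P^2-|\beta|^2\big)+k_{ss}P-|\alpha|^2,\\
J_s&=-\partial_sP+Hk_{ss}-\langle \mathrm{II},\beta\rangle+\operatorname{div}_\gamma\alpha,\\
J_{\rm tan}&=\partial_s\alpha+H\alpha+\operatorname{div}_\gamma\beta-d_\gamma(P+k_{ss}).
\end{aligned}\tag{3}$$

**Lemma 1.** *Let $W=(\xi\otimes\eta,\kappa)$, where $\xi\neq0$ and $\eta,\kappa$ are symmetric. Let $\perp$ denote restriction to $\ker\xi$. Then $\xi_iA^i(g)W=0$ if and only if*
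$$\operatorname{tr}\eta_\perp=\operatorname{tr}\kappa_\perp=0,\qquad \kappa(\xi^\sharp,\cdot)_\perp=0.$$
*In that case, with norms taken in $g$,*
$$-Q(g)[W]=\Big(\tfrac18|\xi|^2|\eta_\perp|^2+\tfrac12|\kappa_\perp|^2,\ \tfrac12\langle\eta_\perp,\kappa_\perp\rangle\,\hat\xi\Big),\tag{4}$$
*and this vector is causal.*

*Proof.* The statement is algebraic. We may take $\bar g$ constant on $\mathbb R^n$, $g=\delta$ and $\xi=dx^1$. Consider the data $(\delta+\epsilon\eta\sin x^1,\ \epsilon\kappa\cos x^1)$. By (2), $\Phi=-\epsilon\,\xi_iA^iW\sin x^1+O(\epsilon^2)$, and the mean of $\Phi$ over a period is $\frac12\epsilon^2Q[W]+O(\epsilon^3)$.

The planes $x^1=\text{const}$ are flat and equidistant, so (3) applies, with all tangential derivatives zero. To first order,
$$(H,P,\alpha)=\epsilon\cos x^1\,\big(\tfrac12\operatorname{tr}\eta_\perp,\ \operatorname{tr}\kappa_\perp,\ \kappa(\partial_1,\cdot)_\perp\big).$$
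This gives the first claim.

If these first-order terms vanish, then $H,P,\alpha$ are periodic and $O(\epsilon^2)$. Their $s$-derivatives therefore have mean $O(\epsilon^3)$. The only other terms of order $\epsilon^2$ in (3) are $-\frac12(|\mathrm{II}|^2+|\beta|^2)$ and $-\langle \mathrm{II},\beta\rangle$. This gives (4). Causality follows from the Cauchy–Schwarz inequality. ∎

**Necessity in Theorem A.** This is an initial-data analogue of a theorem of Green and Wald (see [HL]). We use the following compensated compactness theorem [Ge].

*Let $\mathcal A$ be a first-order differential operator with smooth real coefficients. Suppose $Z_j\rightharpoonup0$ in $L^2_{\rm loc}$ and $\mathcal AZ_j$ is precompact in $H^{-1}_{\rm loc}$. Let $q$ be a smooth field of quadratic forms, nonnegative on the kernel of the principal symbol at every $\xi\ne0$. Then every distributional limit of $q(Z_j)$ is nonnegative.*

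Let $z$ be the Burnett limit of vacuum data $z_j$, and put $Z_j=Y(z_j)-Y(z)$. By (2), $\nabla_i(A^i(g)Z_j)$ is the sum of a locally bounded sequence and $\nabla_i\big((A^i(g)-A^i(g_j))Y(z_j)\big)$. Hence it is precompact in $H^{-1}_{\rm loc}$. The curl of $\nabla(g_j-g)$ is locally bounded.

The symbol kernel of these two conditions consists of the tensors $W$ in Lemma 1 with $\xi_iA^iW=0$. Passing to the limit in (2) gives $\Phi(z)=-\lim Q(g)[Z_j]$. Pair this with any smooth causal section and apply the cited theorem. The causal cone is self-dual, so $\Phi(z)$ is causal. ∎

## 3. Moving errors into a ball

Fix a data set $z$, a connected open set $\Omega\Subset M$ with smooth (possibly empty) boundary, and an open ball $B\subset\Omega$. Fix $n<p<\infty$. Let $L$ be the linearization of $\Phi$ at $z$.

**Proposition 2.** *There is a linear map $S:f\mapsto(h,\pi,\tau)$ whose components are pseudodifferential operators on $M$ of orders $-2,-1,-\infty$, with compactly supported kernels, such that for every $f\in L^p$ supported in $\bar\Omega$,*
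$$L(h,\pi)-\tau=f,\qquad \operatorname{supp}(h,\pi)\subset\bar\Omega,\qquad \operatorname{supp}\tau\subset B .$$

*Proof.* **Prolongation.** Work in a convex coordinate chart $O$. Replace $h,\pi$ by $\frac12(h^{ij}-g^{ij}\operatorname{tr}h)$ and $\pi^{ij}-g^{ij}\operatorname{tr}\pi$. In the target, undo the hat and raise the index. After these invertible pointwise changes,
$$L(h,\pi)=(\partial_i\partial_jh^{ij},\ \partial_i\pi^{ij})+\text{terms linear in }(h,\partial h,\pi).$$
For $\psi=(N,X)$, the first component of $L^*\psi$ is $\partial_i\partial_jN$ plus terms of order at most one in $\psi$. The second is $-\partial_{(i}X_{j)}$ plus terms of order zero. We also have the identity
$$\partial_i\partial_jX_l=\partial_i\partial_{(j}X_{l)}+\partial_j\partial_{(i}X_{l)}-\partial_l\partial_{(i}X_{j)} .$$
Therefore $Z=(\psi,\partial_1\psi,\dots,\partial_n\psi)$ satisfies
$$\partial_iZ=\Gamma_iZ+\big(0,\ C_{i1}L^*\psi,\dots,C_{in}L^*\psi\big).\tag{5}$$
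The $\Gamma_i$ are smooth matrices. The differential operators $C_{ij}$ have order zero on the first component of $L^*\psi$ and order one on the second.

**Integration along segments.** For $x_t=y+t(x-y)$, define a smooth matrix $T(y,x)$ by
$$\tfrac{d}{dt}T(y,x_t)=-T(y,x_t)\,(x-y)^i\,\Gamma_i(x_t),\qquad T(y,y)=I.$$
Write its first block row as $(T^0,T^1,\dots,T^n)$. Below, $j$ runs from $1$ to $n$, so $T^j(y,y)=0$. Integrating (5) gives
$$\psi(y)=T^0(y,x)\psi(x)+T^j(y,x)\partial_j\psi(x)-\int_0^1(x-y)^i\,T^j(y,x_t)\,(C_{ij}L^*\psi)(x_t)\,dt .$$

Average in $x$ against $\omega\in C_c^\infty(O)$ with $\int\omega=1$, and pair with $f\in C_c^\infty(O)$. In the last term use $x_t$ as the new variable. Since $\psi$ is arbitrary, we obtain
$$f=LS_0f+\Pi f,\qquad S_0f=-C_{ij}^*V^{ij}f,\tag{6}$$
where
$$V^{ij}f(x)=\int \mathcal K^i(x,y)\,T^j(y,x)^{\top}f(y)\,dy,$$
$$\mathcal K^i(x,y)=(x-y)^i\int_1^\infty\omega\big(y+s(x-y)\big)s^{n-1}ds,$$
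$$\Pi f(x)=\int\Big[\omega(x)T^0(y,x)-\partial_{x^j}\big(\omega(x)T^j(y,x)\big)\Big]^{\top}f(y)\,dy .$$

The operator $\Pi$ is smoothing, and $\Pi f$ is supported in $\operatorname{supp}\omega$. The section $S_0f$ is supported on the segments from $\operatorname{supp}f$ to $\operatorname{supp}\omega$.

The kernel $\mathcal K^i$ is Bogovskiĭ's kernel, which defines a pseudodifferential operator of order $-1$ and type $(1,0)$ [CM]. Multiplying it by a smooth function that vanishes on the diagonal lowers the order by one. Thus $V^{ij}$ has order $-2$, and the components of $S_0$ have orders $-2$ and $-1$. Identity (6) extends to compactly supported $f\in L^p$.

**Globalization.** Cover $\bar\Omega$ by finitely many coordinate balls $O$ such that $O\cap\bar\Omega$ is $O$ or a half-ball. Split $f$ by a subordinate partition of unity.

For each $O$, choose a chain of coordinate balls $O=O_0,O_1,\dots,O_l$ in which consecutive members meet, $O_1,\dots,O_l\subset\Omega$, and $O_l\subset B$. Apply (6) in $O_0$ with $\operatorname{supp}\omega\subset O_0\cap O_1$. Apply it to the remainder in $O_1$ with $\operatorname{supp}\omega\subset O_1\cap O_2$, and continue along the chain.

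All segments stay in $\bar\Omega$. The final remainders are supported in $B$, and we call their sum $-\tau$. ∎

## 4. Correcting weakly small errors

For $v=(h,\pi,\tau)$ write
$$\mathsf jv=(h,\nabla h,\pi,\tau,\nabla\tau,\nabla^2\tau),\qquad Dv=(\nabla^2h,\nabla\pi).$$
Then $\mathsf jS$ has order $-1$ and $DS$ has order $0$.

**Proposition 3.** *Let $\mathcal R_\lambda(v)=a_\lambda(x,\mathsf jv)Dv+b_\lambda(x,\mathsf jv)$, where $a_\lambda(x,w)$ and $b_\lambda(x,w)$ are smooth for $|w|\le r_0$ and vanish for $x\notin\Omega$. Suppose that, as $\lambda\to\infty$:*

1. *$a_\lambda\to0$ uniformly;*
2. *$b_\lambda$ and $\partial_wb_\lambda$ are uniformly bounded;*
3. *$b_\lambda(x,w(x))\rightharpoonup0$ in $L^p$ for every continuous $w$ with $|w|\le r_0$.*

*Then for large $\lambda$ the equation*
$$\Phi\big(z+(h,\pi)\big)-\Phi(z)-\tau+\mathcal R_\lambda(v)=0\tag{7}$$
*has a smooth solution $v_\lambda$ on $M$, supported in $\bar\Omega$, with $\operatorname{supp}\tau_\lambda\subset B$ and $\mathsf jv_\lambda\to0$ uniformly.*

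*Proof.* **Existence.** By (2),
$$\Phi(z+(h,\pi))-\Phi(z)=L(h,\pi)+a(x,\mathsf jv)Dv+b(x,\mathsf jv),$$
with smooth $a=O(|w|)$ and $b=O(|w|^2)$. Put $v=Sf$, where $f\in L^p$ is supported in $\bar\Omega$. Equation (7) becomes
$$\big[I+(a+a_\lambda)(x,w)\,DS\big]f=-(b+b_\lambda)(x,w),\qquad w=\mathsf jSf.\tag{8}$$

Let $w$ be continuous and supported in $\bar\Omega$, with $|w|\le r$. For small $r$ and large $\lambda$, a Neumann series solves the first equation in (8). The solution $f_\lambda(w)$ is supported in $\bar\Omega$, because $DS$ preserves that condition. It is bounded in $L^p$ independently of $r,\lambda,w$. Hence $\mathcal T_\lambda w=\mathsf jSf_\lambda(w)$ satisfies $\|\mathcal T_\lambda w\|_{W^{1,p}}\le C_0$ for a fixed $C_0$.

Since $p>n$, the set
$$\mathcal W_r=\{w:\ \operatorname{supp}w\subset\bar\Omega,\ \|w\|_\infty\le r,\ \|w\|_{W^{1,p}}\le C_0\}$$
is compact and convex in $C^0$. The map $\mathcal T_\lambda$ is continuous on it.

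Suppose $\lambda_j\to\infty$ and $w_j\to w$ in $\mathcal W_r$. The inverse operators in (8) converge in norm, and $b_{\lambda_j}(x,w_j)\rightharpoonup0$ by hypotheses 2 and 3. So
$$f_{\lambda_j}(w_j)\rightharpoonup-[I+a(x,w)DS]^{-1}b(x,w).$$
As $\mathsf jS:L^p\to C^0$ is compact, it follows that
$$\limsup_{\lambda\to\infty}\ \sup_{w\in\mathcal W_r}\|\mathcal T_\lambda w\|_\infty\le Cr^2 .$$
Thus $\mathcal T_\lambda$ preserves $\mathcal W_r$ for small $r$ and $\lambda\ge\lambda(r)$. Schauder's theorem gives a fixed point. Letting $r\to0$ slowly as $\lambda\to\infty$ gives $\mathsf jv_\lambda\to0$.

**Smoothness.** Fix a large $\lambda$ and write (8) as $(I+\tilde a\,G)f=\tilde b$, with $G=DS$. Here $\tilde a,\tilde b\in W^{1,p}$ and $\|\tilde a\|_\infty$ is as small as we wish. The inequality $\|u\|_\infty\le\delta\|u\|_{W^{1,p}}+C_\delta\|u\|_p$ gives
$$\|\tilde aGu\|_{W^{1,p}}\le\tfrac12\|u\|_{W^{1,p}}+C\|u\|_p,\qquad\|\tilde aGu\|_p\le\tfrac12\|u\|_p .$$
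So $\tilde aG$ is a contraction on $L^p$, and also on $W^{1,p}$ with an equivalent norm. Consequently,
$$u\in L^p,\quad (I+\tilde aG)u\in W^{1,p}\quad\Longrightarrow\quad u\in W^{1,p}.\tag{9}$$

In particular $f\in W^{1,p}$. Suppose $f\in W^{l,p}$ with $l\ge1$. Then $w,\tilde a,\tilde b\in W^{l+1,p}$. For a product $\mathcal D$ of $l$ covariant derivatives along smooth vector fields,
$$(I+\tilde aG)\mathcal Df=\mathcal D\tilde b-[\mathcal D,\tilde a]Gf-\tilde a[\mathcal D,G]f .$$
The right side lies in $W^{1,p}$, since this space is an algebra and $[\mathcal D,G]$ has order $l-1$. By (9), $f\in W^{l+1,p}$. These are Sobolev spaces on $M$, so $f$ and $v$ are smooth across $\partial\Omega$ as well. ∎

Taking $\mathcal R_\lambda=-\lambda^{-1}\phi\, e_0$ gives the following.

**Lemma 4.** *For $\phi\in C_c^\infty(\Omega)$ and small $\epsilon>0$ there are data $z_\epsilon$, equal to $z$ outside $\Omega$, with*
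$$\Phi(z_\epsilon)=\Phi(z)+\epsilon\phi\, e_0+\tau_\epsilon,\qquad\tau_\epsilon\in C_c^\infty(B).$$
*As $\epsilon\to0$, $z_\epsilon\to z$ in $C^1\times C^0$ and $\tau_\epsilon\to0$ uniformly.*

## 5. Replacing matter by waves

Let $\mathcal V$ be the manifold of triples $(x,g,\sigma)$, where $g$ is an inner product on $T_xM$ and $\sigma$ is timelike at $x$. The next lemma is modelled on Nash's decomposition of a metric into primitive ones.

**Lemma 5.** *Let $\mathcal V_0\subset\mathcal V$ be compact. There are finitely many $u_\nu\in C^\infty(M)$, and smooth compactly supported functions $\eta_\nu(x,g,\sigma)\in S^2T_x^*M$ on $\mathcal V$, with the following properties. Put*
$$W_\nu=\big(du_\nu\otimes\eta_\nu,\ \tfrac12|du_\nu|_g\,\eta_\nu\big).$$
*Then on $\mathcal V_0$,*
$$\partial_iu_\nu\,A^i(g)W_\nu=0,\qquad \tfrac12\sum_\nu Q(g)[W_\nu]=-\sigma,\qquad\sum_\nu|W_\nu|_g\le C_n\sqrt{\sigma^0}.\tag{10}$$
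*Moreover $du_\nu\ne0$ on $\operatorname{supp}\eta_\nu$, and $d(u_\nu\pm u_{\nu'})\neq0$ on $\operatorname{supp}\eta_\nu\cap\operatorname{supp}\eta_{\nu'}$ for $\nu\ne\nu'$.*

*Proof.* At a given point of $\mathcal V$, the covector $\sigma^1/\sigma^0$ lies in the open unit ball. It is therefore interior to a simplex with $n+1$ unit vertices. Choose functions $u_0,\dots,u_n$ such that the $\widehat{du_\nu}$ are these vertices. Near the given point,
$$\sigma=\sum_\nu\rho_\nu\,\big(1,\ \widehat{du_\nu}/|du_\nu|_g\big)$$
with smooth positive coefficients $\rho_\nu$.

Since $n\ge3$, we can locally choose $g$-orthonormal covectors $e,e'$ orthogonal to $du_\nu$, depending smoothly on the point of $\mathcal V$. Set
$$\eta_\nu=2\sqrt{\rho_\nu}\,|du_\nu|_g^{-1}(e\otimes e-e'\otimes e').$$
Lemma 1 gives the two identities in (10) locally, and $|W_\nu|_g^2=10\rho_\nu$.

Cover $\mathcal V_0$ by finitely many such neighbourhoods, refined to have multiplicity at most $\dim\mathcal V+1$. Multiply the local amplitudes by subordinate cutoffs whose squares sum to one on $\mathcal V_0$. The identities persist, and the multiplicity bound gives the inequality.

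Finally, replacing $(u_\nu,\eta_\nu)$ by $(c_\nu u_\nu,\eta_\nu/c_\nu)$ does not change $W_\nu$. A rapidly increasing choice of positive constants $c_\nu$ gives the last assertion. ∎

### Proof of Theorem B for compactly supported $\sigma$

We also prove the bound
$$|Y(z_j)-Y(z)|_g\le C_n\sqrt{\sigma^0}+o(1)\quad\text{uniformly on }M.\tag{11}$$

Choose $\Omega$ as in Section 3 with $\operatorname{supp}\sigma\subset\Omega\Subset U$. Choose a ball $B$ on whose closure $\sigma$ is timelike. Take $\chi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $\operatorname{supp}\sigma$.

**Reduction.** Apply Lemma 4 with $\phi=\chi^2$. For small $\epsilon$ the section $\sigma'=\sigma+\epsilon e_0+\tau_\epsilon$ is timelike everywhere, and
$$\Phi(z_\epsilon)-\chi^2\sigma'=\Phi(z)-\sigma .$$
The constant in (11) does not depend on $\epsilon$, and the weak-$*$ topology is metrizable on bounded sets. By a diagonal argument it suffices to treat $z_\epsilon$ and $\chi^2\sigma'$. So assume that $\sigma=\chi^2\sigma'$ with $\sigma'$ timelike everywhere.

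**The ansatz.** For small $r_0$, apply Lemma 5 to
$$\mathcal V_0=\{(x,\ g(x)+h,\ \sigma'(x)+\tau):\ x\in\bar\Omega,\ |h|,|\tau|\le r_0\}.$$
Given $v=(h,\pi,\tau)$, put $z'=(g',k')=z+(h,\pi)$. From now on $\eta_\nu$ and $W_\nu$ denote the functions of Lemma 5, evaluated at $(x,g',\sigma'+\tau)$ and multiplied by $\chi$. With $\theta_\nu=\lambda u_\nu$, define $\tilde z=(\tilde g,\tilde k)$ by
$$\tilde g=g'+\lambda^{-1}\sum_\nu\eta_\nu\sin\theta_\nu,\qquad \tilde k=k'+\tfrac12\sum_\nu|du_\nu|_{g'}\,\eta_\nu\cos\theta_\nu .$$
The waves are thus polarized with respect to the unknown metric $g'$. We have
$$\tilde Y:=Y(\tilde z)=Y(z')+\sum_\nu W_\nu\cos\theta_\nu+\lambda^{-1}\sum_\nu(\nabla\eta_\nu,0)\sin\theta_\nu .\tag{12}$$
The tensors $\eta_\nu$, $W_\nu$ and their first derivatives are smooth functions of $(x,\mathsf jv)$. The tensor $\nabla^2\eta_\nu$ is affine in $Dv$, with coefficients of the same kind.

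**The error.** Insert (12) into (2), written as
$$\Phi(\tilde z)=A^i(\tilde g)\nabla_i\tilde Y+\partial_gA^i(\tilde g)[\nabla_i\tilde g]\,\tilde Y+Q(\tilde g)[\tilde Y]+c(x,\tilde g).$$
Taylor expand the coefficients about $g'$. Besides $\Phi(z')$, the following terms occur.

- The term of order $\lambda$ is $-\lambda\sum_\nu\partial_iu_\nu A^i(g')W_\nu\sin\theta_\nu$. It vanishes by (10).
- The order-one self-interaction of the $\nu$-th wave is
$$\partial_iu_\nu\,\partial_gA^i(g')[\eta_\nu]W_\nu\,(\cos^2\theta_\nu-\sin^2\theta_\nu)+Q(g')[W_\nu]\cos^2\theta_\nu .$$
By (10), the non-oscillating parts of these terms sum to $-\chi^2(\sigma'+\tau)$.
- Each remaining order-one term is a smooth function of $(x,\mathsf jv)$ times the sine or cosine of $\theta_\nu$, $2\theta_\nu$, or $\theta_\nu\pm\theta_{\nu'}$ with $\nu\ne\nu'$. The phase has no critical point on the support of the coefficient.
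- All other terms are affine in $Dv$. Their coefficients, and the derivatives of those coefficients in $\mathsf jv$, are $O(\lambda^{-1})$.

Therefore
$$\Phi(\tilde z)=\Phi(z')-\chi^2(\sigma'+\tau)+\mathcal R_\lambda(v),$$
where $\mathcal R_\lambda$ satisfies the hypotheses of Proposition 3. Hypothesis 3 follows from the Riemann–Lebesgue lemma.

**Conclusion.** Let $v=v_\lambda$ solve (7). Since $\tau$ is supported in $B$, we have $\chi^2\tau=\tau$. Hence $\Phi(\tilde z)=\Phi(z)-\sigma$ exactly. The data $\tilde z$ are smooth and equal $z$ outside $\Omega$. Since $\mathsf jv_\lambda\to0$ uniformly, (12) and (10) give Burnett convergence and (11).

If $k=0$ and $\sigma^1=0$, delete $k$, $\pi$, $X$ and the momentum equation throughout Sections 3–5. In Lemma 5 use one phase in each neighbourhood, with $\rho_\nu=2\sigma^0$ and $W_\nu=(du_\nu\otimes\eta_\nu,0)$. Formula (4) again gives (10), and the rest of the proof is unchanged. ∎

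### Proof of Theorem B for noncompact $U=M$

Fix a locally finite cover by connected open sets $U_i\Subset M$, and a partition of unity $0\not\equiv\phi_i\in C_c^\infty(U_i)$. Order the sets $\{\phi_i>0\}$ so that the first contains a point where $\sigma$ is timelike and each later one meets an earlier one.

Apply Lemma 4 successively inside each $U_i$, with $\phi=\phi_i$. Each time, choose a ball $B\subset\{\phi_i>0\}$ on whose closure the current $\sigma$ is timelike, and add $\epsilon_i\phi_ie_0+\tau_i$ to $\sigma$. This preserves $\Phi(z)-\sigma$. For small $\epsilon_i$, the new $\sigma$ is causal, remains timelike where it was, and is timelike on $\{\phi_i>0\}$. The process stabilizes on compact sets. It makes $\sigma$ timelike everywhere, with changes in $g$, $Y$ and $\sigma$ uniformly smaller than any given $\delta>0$.

Now use the compact case to remove $\phi_1\sigma,\phi_2\sigma,\dots$ in turn, working inside $U_1,U_2,\dots$. Fix a dense sequence of test tensors in $L^1$. At step $i$, make each of the following smaller than $2^{-i}\delta$:

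- the change in $g$;
- the $o(1)$ term in (11);
- the pairings of the change in $Y$ with the first $\lfloor1/\delta\rfloor$ test tensors.

This process also stabilizes on compact sets. If $\mathfrak n(x)$ counts the $U_i$ containing $x$, the total change in $Y$ is at most
$$C_n\,\mathfrak n(x)\big(1+\sqrt{\sigma^0(x)}\big).\tag{13}$$
Letting $\delta\to0$ gives the required sequence. ∎

## 6. Sufficiency in Theorem A

Let $z$ satisfy the DEC. Theorem B applies directly unless $\mu\equiv|J|$. The arguments below cover that case too.

### Noncompact $M$

Given a compact set, choose a properly embedded tube $[0,\infty)\times\bar D^{n-1}$ disjoint from it. Define $\iota:M\to M$ to be the identity off the tube, and on the tube set
$$\iota(s,y)=\Big(\int_0^s\big(1-\chi(y)\zeta(t)\big)\,dt,\ y\Big).$$
Here $\chi\in C_c^\infty(D^{n-1};[0,1])$ equals $1$ near $0$. The smooth function $0\le\zeta<1$ vanishes near $0$ and satisfies $\int_0^\infty(1-\zeta)<\infty$. Then $\iota$ is an open embedding whose image misses a ball.

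Let $\phi\ge0$ be a nonzero bump function in that ball, and apply Theorem B with $\sigma=\Phi(z)+\phi e_0$. The data $\iota^*z_j$ are vacuum on all of $M$ and converge to $z$ on the given compact set. Exhaust $M$ and take a diagonal sequence. The bound (13), for one fixed cover, makes this sequence locally bounded.

### Closed $M$

Take $\bar g=g$. We may assume that $z$ is not vacuum.

**Proposition 6.** *If $M$ is closed and $z$ satisfies the DEC with $\mu\not\equiv0$, then $L(h,\pi)$ is everywhere timelike for some smooth $(h,\pi)$.*

Given this, $\Phi(z+\epsilon(h,\pi))$ is timelike for small $\epsilon>0$. Theorem B, the bound (11) and a diagonal argument then complete the proof of Theorem A.

*Proof.* Suppose the conclusion fails. Steps 1 and 2 follow the link between non-improvable data and null dust found by Huang and Lee [HuL].

**Step 1: a causal element of the cokernel.** By the Hahn–Banach theorem in $C^0$, there is a nonzero measure $\psi=(N,X)$ with $L^*\psi=0$ that is nonnegative on causal sections. By (5), $\psi$ is smooth, so $N\ge|X|$. At a zero of $N$ the whole 1-jet of $\psi$ would vanish, and (5) would force $\psi\equiv0$. Hence $N>0$.

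Scaling gives $\Phi(c^2g,ck)=c^{-2}\Phi(z)$, so $\Phi(z)$ lies in the range of $L$. The nonnegative function $N\mu+J(X)$ therefore has integral zero, and so it vanishes. Thus $J=-\mu X^\flat/N$ everywhere, and $|X|=N$ wherever $\mu>0$.

**Step 2: the Killing development.** On $\mathbb R\times M$ let
$$\mathbf g=-N^2dt^2+g_{ij}(dx^i+X^idt)(dx^j+X^jdt).$$
It has the Killing field $K=\partial_t=N\mathbf n+X$, where $\mathbf n$ is the unit normal to $M$. The $\pi$-component of $L^*\psi=0$ reads $k=-\mathcal L_Xg/(2N)$. So $k$ is the second fundamental form of $M$, and the Einstein tensor satisfies $\mathbf G(\mathbf n,\mathbf n)=\mu$ and $\mathbf G(\mathbf n,\cdot)|_{TM}=J$.

Vary $g$ in a direction $h$, keeping $N,X$ fixed and maintaining $k=-\mathcal L_Xg/(2N)$. Along this variation,
$$\int\big(N\mu+J(X)\big)dv_g=\tfrac12\int N\big(R_g+|k|^2-(\operatorname{tr}k)^2\big)dv_g=\tfrac12\int R_{\mathbf g}\,N\,dv_g .$$
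The derivative of the right side is $-\frac12\int N\langle\mathbf G|_{TM},h\rangle$. On the left, the integrand vanishes at $z$, and $\delta\hat J=\delta J-\frac12h(J^\sharp,\cdot)$. Since $L^*\psi=0$, the derivative of the left side is $\frac12\int h(J^\sharp,X)$.

Hence $\mathbf G_{ij}=\mu X_iX_j/N^2$. With $\rho=\mu/N^2$ we conclude that
$$\mathbf{Ric}=\mathbf G=\rho\,K^\flat\otimes K^\flat,\qquad\rho\,\mathbf g(K,K)=0 .\tag{14}$$

**Step 3: $K$ is null and twist-free.** Let $\mathbf D$ be the connection of $\mathbf g$, and put $F_{ab}=\mathbf D_aK_b$ and $V=\frac12\mathbf g(K,K)$. Killing's equation and (14) give
$$\mathbf D^aF_{ab}=0,\qquad\mathbf D_aV=F_{ab}K^b,\qquad\Box V=F_{ab}F^{ab}.$$
Using also $[K,\mathbf DV]=0$, the Maxwell tensor $\mathbf T_{ab}=F_{ac}F_b{}^c-\frac14\mathbf g_{ab}F_{cd}F^{cd}$ satisfies
$$\mathbf T_{ab}K^b=-\mathbf D^c\Big(VF_{ac}+\tfrac14(K_a\mathbf D_cV-K_c\mathbf D_aV)\Big).$$
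This is the divergence of a 2-form, so $\int_M\mathbf T(\mathbf n,K)=0$.

Let $\mathcal B=F|_{TM}=\frac12dX^\flat$, with $|\mathcal B|^2=\mathcal B_{ij}\mathcal B^{ij}$. Completing the square gives
$$2N\,\mathbf T(\mathbf n,K)=|dV|_g^2+\Big(\tfrac12N^2|\mathcal B|^2-|\mathcal B(X,\cdot)|^2\Big).$$
Both terms are nonnegative, so both vanish. Thus $V$ is constant, and it is zero because $\mu\not\equiv0$. Then $|X|=N$ everywhere, and the second term shows that $dX^\flat$ vanishes on $X^\perp$. So $X^\perp$ is tangent to a foliation.

**Step 4: $X^\flat$ is closed.** Locally $X^\flat=e^\varphi du$ and
$$\mathbf g=2e^\varphi\,du\,dt+e^{2\varphi}N^{-2}du^2+\gamma_u .$$
For the rest of this proof, $\nabla$ and $\Delta$ act along the leaves, with metric $\gamma$.

The rescaling $(u,t)\mapsto(u_0+\epsilon u,\ t/\epsilon)$ preserves the $ut$ and leaf components of $\mathbf{Ric}$ at $u_0$. As $\epsilon\to0$ the metric becomes a warped product. The warped product formulas and (14) give
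$$\Delta\varphi+|\nabla\varphi|^2=0,\qquad \operatorname{Ric}_\gamma=\nabla^2\varphi+\tfrac12\nabla\varphi\otimes\nabla\varphi .$$
Bochner's formula then yields
$$(\Delta+\nabla\varphi\cdot\nabla)|\nabla\varphi|^2\ge|\nabla\varphi|^4.$$
Since $\varphi$ is determined up to a function of $u$, the function $|\nabla\varphi|^2$ is defined on all of $M$. Evaluating at its maximum shows that it vanishes. So $X^\flat$ is closed, we may take $\varphi=0$, and the leaves are Ricci-flat.

**Step 5: $\rho=0$.** Put $\ell=\frac12\partial_u\gamma$ and $\vartheta=\operatorname{tr}_\gamma\ell$, where $\partial_u=X/N^2$. The remaining components of (14) are
$$\operatorname{div}_\gamma\ell=\nabla\vartheta,\qquad \rho=-\tfrac12\Delta N^{-2}-\partial_u\vartheta-|\ell|^2 .$$
Integrate against the measure $N\,dv_g=du\,dv_\gamma$. For this measure leafwise divergences integrate to zero, and $\partial_u$ has divergence $\vartheta$.

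Let $\omega>0$ be smooth and constant on leaves, and let $f\in C^\infty(M)$. By the first equation and Ricci-flatness, $\int\omega\big((\operatorname{tr}\ell)^2-|\ell|^2\big)$ is unchanged when $\ell$ is replaced by $\ell-\nabla^2f$. Therefore
$$\int\omega\rho=\int\Big[\vartheta\,\partial_u\omega+\omega(\vartheta^2-|\ell|^2)\Big]\le\int\Big[\vartheta\,\partial_u\omega+\omega(\vartheta-\Delta f)^2\Big].\tag{15}$$

The closed form $X^\flat$ has no zeros, so its group of periods is nontrivial. There are two cases.

*The periods are discrete.* The leaves are then the compact fibres of a bundle over a circle. Let $\bar\vartheta$ be the leafwise mean of $\vartheta$. Solve $\Delta f=\vartheta-\bar\vartheta$ and take $\omega=1/\operatorname{Vol}(\text{leaf})$. Then $\partial_u\omega=-\bar\vartheta\omega$, and the right side of (15) is zero.

*The periods are dense.* Take $\omega=1$. All powers of a formally self-adjoint first-order differential operator on a closed manifold are essentially self-adjoint [Ch]. Applied to the leafwise $d+d^*$, this shows that $\Delta$ is essentially self-adjoint. So an $L^2$ function orthogonal to $\Delta C^\infty(M)$ has zero leafwise gradient.

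The flow of $\partial_u$ identifies the universal cover with the product of $\mathbb R$ and a connected leaf. There such a function depends only on $u$ and has a dense group of periods, so it is constant. Since $\int\vartheta=0$, it follows that $\vartheta$ lies in the $L^2$ closure of $\Delta C^\infty(M)$. The right side of (15) can thus be made arbitrarily small.

In both cases $\rho\equiv0$, contradicting $\mu\not\equiv0$. ∎

## 7. Applications

By Theorem B, it is enough to construct data satisfying the DEC. The first lemma is a variant of corner smoothing as in [Mi, BMN].

**Lemma 7.** *Let $z^\pm$ be as in Corollary C, but assume only the DEC instead of vacuum. For small $\epsilon$ there are data equal to $z^\pm$ for $\pm s\ge\epsilon$, with $\Phi$ timelike for $|s|<\epsilon$.*

*Proof.* Choose a smooth function $b$ vanishing for $s\le-\epsilon$, such that $b''$ is even, has integral $1$, is positive exactly on $(-\epsilon,\epsilon)$, and is nondecreasing on $[-\epsilon,0]$. Then $b(s)-s=b(-s)$. Set
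$$g=g^-+b(s)\,\frac{g^+-g^-}{s},\qquad k=k^-+b'(s)(k^+-k^-).$$
The quotient is smooth because $g^+=g^-$ at $s=0$.

Now $\Phi(g,k)$ is a smooth function of $(x,b,b',b'')$, affine in $b''$. By (3), on $[-\epsilon,0]$,
$$\Phi(g,k)=\Phi(z^-)+b''\big(\Theta+O(\epsilon)\big)+O(b+b').$$
Here $\Theta$ has energy $H^--H^+$, and its momentum is the hat of $(P^--P^+)ds+\alpha^+-\alpha^-$. It is timelike by (1).

On this interval $b'\le\epsilon b''$ and $b\le\epsilon b'$, so the last error is $O(\epsilon b'')$. Hence $\Phi(g,k)$ is timelike where $b''>0$. The interval $[0,\epsilon]$ is handled symmetrically, by expanding about $z^+$. ∎

**Lemma 8.** *Let $z$ satisfy the DEC near $\Sigma$, with $|P|>|H|$ on $\Sigma$, and let $M_0$ be as in Corollary D. Then $z|_{s\le0}$ extends across $M_0$ to data that satisfy the DEC, strictly somewhere, and agree with $z$ near $\Sigma$.*

*Proof.* Replacing $k$ by $-k$ if necessary, assume $P>|H|$ for $0\le s\le\delta$. Identify this region with a collar of $\partial M_0$, and extend $z$ arbitrarily over $M_0$.

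Let $I\subset(0,\delta)$ be a compact interval. Let $\zeta\ge0$ be smooth, equal to $0$ before $I$, and equal to $1$ after $I$ and on the rest of $M_0$. Let $0\le\chi\in C_c^\infty(0,\delta)$ equal $1$ on $I$. Put $f=C_1\zeta$ and $\phi=C_2\chi(s)$, and replace $k$ by $k+fg+\phi\,ds^2$. The new densities are
$$\mu'=\mu+(n-1)f\operatorname{tr}k+\tfrac{n(n-1)}2f^2+\phi\,\big(P+(n-1)f\big),$$
$$J'=J-(n-1)\,df+\phi H\,ds .$$
The terms containing $\phi$ increase $\mu'-|J'|$ by at least $\phi(P-|H|)\ge0$. So the DEC holds before $I$. Choose $C_1$ large, so that it holds strictly after $I$. Then choose $C_2$ large, so that it holds on $I$. ∎

**Proof of Corollaries C and D.** Apply Lemma 7 (with $\epsilon/2$) or Lemma 8. Then apply Theorem B with $\sigma=\Phi$, and with $U=\{|s|<\epsilon\}$ or $U=\operatorname{int}M_0$ respectively. ∎

**Proof of Corollary E.** Use ingoing Kerr coordinates $(v,r,\theta,\phi)$ with $r>0$, and put
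$$\varrho^2=r^2+a^2\cos^2\theta,\qquad\Delta_r=r^2-2mr+a^2,\qquad\Xi=(r^2+a^2)^2-a^2\Delta_r\sin^2\theta .$$
The hypersurface $v=F(r)$ is spacelike exactly when
$$a^2\sin^2\theta-2(r^2+a^2)F'+\Delta_rF'^2<0.\tag{16}$$
The Kerr–Schild slice $F'=1$ satisfies this.

Where $\Delta_r\neq0$, the spheres of constant $(v,r)$ are Boyer–Lindquist spheres. Their area element is $\sqrt\Xi\,\sin\theta\,d\theta\,d\phi$, and $\partial_r\Xi>0$. By the $t$–$\phi$ reflection symmetry, their mean curvature vector is proportional to the spacetime gradient of $r$. Hence
$$H^2-P^2=\varrho^{-2}\Delta_r\,\big(\partial_r\log\sqrt\Xi\big)^2.\tag{17}$$
If $|a|<m$, choose a radius with $\Delta_r<0$ and apply Corollary D with $M_0$ a ball.

For the extremal case, normalize $a=m=1$ and take $r_0<1$ close to $1$. As $\Delta_r\ge0$, condition (16) is convex in $F'$. We may therefore choose a spacelike slice with $F'=1$ for $r\ge(1+r_0)/2$ and $F'=(r^2+1)/\Delta_r$ near $r_0$.

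Near $r_0$ this is a Boyer–Lindquist slice. Its lapse is $\varrho\sqrt{\Delta_r/\Xi}$ and its angular velocity is $2r/\Xi$. Thus
$$P^+=0,\qquad|\alpha^+|=\frac{\Xi\sin\theta}{2\varrho^3}\,\big|\partial_r(2r/\Xi)\big| .$$
Write $x=\cos\theta$ and $y=x^2$. As $r_0\to1$, we have $H^+\to0$ by (17), and $|\alpha^+|\to\sqrt{1-y}\,(1+y)^{-3/2}$. The metric of the sphere $r=r_0$ converges smoothly to
$$\gamma=q^{-1}dx^2+4q\,d\phi^2,\qquad q=\frac{1-x^2}{1+x^2}.$$

We attach an explicit collar, of the type used in [MS]. The Gauss curvature of $\gamma$ is $K_\gamma=(2-6y)/(1+y)^3$, and $\Delta_\gamma u=(qu')'$ for functions of $x$. For $u=1+\frac34x^2$,
$$K_\gamma u-\Delta_\gamma u=\frac{\frac12+3y^2+\frac32y^3}{(1+y)^3}>\frac13 .$$
Indeed, three times the numerator minus the denominator equals $6(y-\frac14)^2+\frac18+\frac72y^3$.

Let $l(w)$ solve $l''=1/(30l^2)$ with $l(0)=\frac15$ and $l'(0)=0$. Then $l'^2=\frac13-\frac1{15l}$ and $2ll''+l'^2=\frac13$. The metric $g^-=u^2dw^2+l^2\gamma$ has
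$$R_{g^-}=\frac{2}{l^2u^2}\Big(u\,(K_\gamma u-\Delta_\gamma u)-\frac13\Big)>0 .$$
Its sphere $w=0$ is minimal. Its sphere with $w>0$ and $l=1$ has metric $\gamma$ and mean curvature
$$H^-=\frac4{\sqrt{15}\,u}>\frac1u\ge\frac{\sqrt{1-y}}{(1+y)^{3/2}} .$$

These strict inequalities persist when $\gamma$ is replaced by the metric of the sphere $r=r_0$, for $r_0$ close to $1$. Set $k^-=-\epsilon g^-$ with $\epsilon>0$ small. Then the DEC holds on the collar, (1) holds at $l=1$, and $|P|>|H|$ at $w=0$.

Lemma 7 joins the collar to the Kerr slice, and Lemma 8 closes it with a ball. The resulting data on $\mathbb R^3$ satisfy the DEC, with all matter strictly inside the sphere $r_1=(1+r_0)/2$. Theorem B removes the matter without changing the region $r\ge r_1$. ∎

**Proof of Corollary F.** If $f\not\equiv R_g$, apply Theorem B with $k=0$ and $\sigma=\frac12(R_g-f)e_0$.

By [BMN], for $n\ge3$ the hemisphere has a metric $g$ that is round near the boundary and satisfies $R_g\ge n(n-1)$, strictly somewhere. Take $f=n(n-1)$. If infinitely many of the resulting metrics were isometric to the round hemisphere, their uniform limit $g$ would be too, by the Arzelà–Ascoli and Myers–Steenrod theorems. This contradicts $R_g\not\equiv n(n-1)$. ∎
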